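\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}\newcommand{\cW}{\mathcal W}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}\newcommand{\hot}{\widehat\otimes}

\begin{document}
\title[Cusp forms of weight $(j,2)$]{The levels at which all Siegel cusp forms of degree $2$ and weight $(j,2)$ are Yoshida lifts}
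\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Siegel cusp forms of degree $2$, weight $\Sym^j\otimes\det^2$ and principal level $N$ are spanned by Yoshida lifts for every $j$ if and only if $N\le4$. The case $N=2$ is a conjecture of Cl\'ery and van der Geer. In level $3$ we deduce a dimension formula and answer a question on the cohomology of a Bianchi group.
\end{abstract}
\maketitle

\section{Introduction}

Neither the trace formula nor the Riemann--Roch theorem counts Siegel cusp forms of degree $2$ and weight $(j,2)$, the weight given by $\Sym^j\otimes\det^2$. Let $S_{j,2}(\Gamma_2[N])$ be the space of these forms on the principal congruence subgroup of level $N$ of $\Gamma_2=\mathrm{Sp}(4,\ZZ)$. One source of them is the Yoshida lift. It starts from two distinct elliptic newforms $f,g$ of weight $j+2$ with the same character, and yields cusp forms with spinor $L$-function $L(s,f)L(s,g)$. We write $YS_{j,2}(\Gamma_2[N])$ for the span of these lifts.

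Cl\'ery and van der Geer \cite{CG} conjectured that in level $2$ there are no other cusp forms. They proved this for $j<12$. They also proved it for forms on $\Gamma_2$ when $j\le52$, and for forms on $\Gamma_2$ with the quadratic character $\epsilon$ when $j\le30$. Smaller ranges on $\Gamma_2$ are due to Ibukiyama, Wakatsuki and Uchida, and to Chenevier; see \cite{CG}. We determine all the levels for which the statement of the conjecture holds.

\begin{theorem}\label{main}
We have $S_{j,2}(\Gamma_2[N])=YS_{j,2}(\Gamma_2[N])$ for all $j\ge0$ if and only if $N\le4$.
\end{theorem}

Below a superscript $\pm$ denotes an Atkin--Lehner eigenspace.

\begin{corollary}\label{para}
For every $j$ we have $S_{j,2}(\Gamma_2)=(0)$ and
\[
\dim S_{j,2}(\Gamma_2,\epsilon)=\dim S^+_{j+2}(\Gamma_0(2))^{\rm new}\cdot\dim S^-_{j+2}(\Gamma_0(2))^{\rm new}.
\]
There is no non-zero paramodular cusp form of weight $(j,2)$ and level dividing $9$ or $16$.
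\end{corollary}

For level $3$ put $a_k^\pm=\dim S_k^\pm(\Gamma_0(3))^{\rm new}$ and
\[
\sum_k b_kt^k=\frac{t^4+t^5+t^7+t^8}{(1-t^4)(1-t^6)}.
\]

\begin{theorem}\label{three}
With $k=j+2$ we have
\[
\dim S_{j,2}(\Gamma_2[3])=\begin{cases}
15\binom{a_k^+}2+15\binom{a_k^-}2+6a_k^+a_k^-+10\binom{b_k}2&j\text{ even},\\[2pt]
20\binom{b_k}2&j\text{ odd}.\end{cases}
\]
\end{theorem}

So the space vanishes for $j\le5$, and for $j=6,\dots,12$ it has dimension $10,0,6,20,10,20,37$. The case of level $3$ also answers a question of Finis, Grunewald and Tirao \cite[\S1.2]{FGT}.

\begin{corollary}\label{bianchi}
For every $n$ the space $H^1_{\rm cusp}(\mathrm{SL}(2,\ZZ[\zeta_3]),\Sym^n\otimes\overline{\Sym}{}^n)$ is spanned by base change classes.
\end{corollary}

We outline the proof for $N=3,4$. Let $p$ be the prime dividing $N$ and let $\rho$ be the $p$-adic Galois representation of an eigenform. We first show that $\rho$ is de Rham, so that its Sen operator $\Theta$ satisfies $\Theta^2=(j+1)\Theta$. (The results of Jorza and Mok recalled in \cite{Weiss} need $p\nmid N$.) Suppose that $\rho$ is irreducible. Using complements of hyperplanes that parametrize curves of genus $2$, we show that $\rho$ is trivial modulo $N$ over $\QQ(\zeta_N)$. This forces $\Theta$ and complex conjugation to generate the full matrix algebra. Two matrices that satisfy quadratic equations cannot do so in dimension $4$. Hence $\rho$ is reducible, and the form is a lift.

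Like the appendix of \cite{CG}, we rely on Arthur's classification \cite{Arthur}, here in the form \cite{GeeT}.

\section{Modular Forms and Galois Representations}

The adelic cusp forms of weight $(j,2)$ and level $N$ form a sum of $\varphi(N)$ copies of $S_{j,2}(\Gamma_2[N])$. This sum decomposes according to cuspidal representations $\pi$ of $\GSp_4$. We say that $\pi$ is of \emph{general type} if its transfer to $\GL_4$ is cuspidal. It is of \emph{Yoshida type} if the transfer is a sum of two distinct cuspidal representations of $\GL_2$ that have the central character of $\pi$.

The part of Yoshida type is stable under $\GSp_4(\ZZ/N)$ and under twists by characters modulo $N$. So it consists of $\varphi(N)$ copies of one subspace, and this is $YS_{j,2}(\Gamma_2[N])$. For $j>0$ no other type occurs \cite{GeeT}, because the other Arthur parameters need two entries of the infinitesimal character that differ by $1$.

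For $N\le4$ we have $S_{0,2}(\Gamma_2[N])=(0)$. Indeed, there are no elliptic cusp forms of weight $2$ and level $N$. So a form in this space vanishes on every translate of the diagonal, and its quotient by Igusa's $\chi_5$ is holomorphic of negative weight. The positive half of Theorem \ref{main} thus follows from the next statement.

\begin{theorem}\label{nogeneral}
For $N=3,4$ and $j>0$ there is no $\pi$ of general type of weight $(j,2)$ and level $N$.
\end{theorem}

Until the end of Section \ref{sec-proof} we take $(N,p)=(4,2)$ or $(3,3)$, fix $j>0$, and put
\[
w=j+1,\quad K=\QQ(\zeta_N),\quad G=\mathrm{Gal}(\overline\QQ/\QQ),\quad C=\mathbb C_p,\quad B=B_{\rm dR}^+/t^{w+1}.
\]
The ring $B$ is a Banach algebra containing $\overline\QQ_p$. The cyclotomic character $\chi$ has Hodge--Tate weight $1$, and $c\in G$ is a complex conjugation.

Let $Y/\QQ$ be the moduli scheme of principally polarized abelian surfaces with level $N$ structure. Let $\cK\subset\GSp_4(\ZZ_p)$ be the principal congruence subgroup of level $N$. Through the Tate module, representations of $\cK$ give local systems on $Y$. The similitude character $\mathrm{sim}$ gives $\ZZ_p(1)$.

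Let $X/\ZZ_p$ be the scheme of Lagrangian quotients $\cO^4\to\cE$, and put $\cW_k=\Sym^j\cE\otimes(\det\cE)^k$. We have $\Omega^3_X=(\det\cE)^{-3}\otimes\mathrm{sim}^3$. For $k\ge4$ put
\[
V_k=H^0(X,\cW_k\otimes\Omega_X^3),\qquad u=k-2 .
\]
Kempf's vanishing theorem, Serre duality and Weyl's dimension formula give
\begin{equation}\label{kempf}
R\Gamma(X,\cW_k^\vee)=V_k^\vee[-3],\qquad
c_k:=\frac{\operatorname{rank}V_k}{j+1}=\frac{u(w+u)(w+2u)}6 .
\end{equation}
The bundle $\cW_{-1}$ is the direct image of a line bundle on the full flag scheme that has degree $-1$ on the fibres of the other projection. So it is acyclic, and by duality
\begin{equation}\label{acyclic}
R\Gamma(X,\cW_2^\vee)=0 .
\end{equation}

Let $H_k$ be the inner cohomology $H^3_!(Y_{\overline\QQ},V_k\otimes\QQ_p)$ and let $\cL_k\subset H_k$ be the image of $H^3_c(Y_{\overline\QQ},V_k)$. Hecke correspondences at primes $q\ne p$ act on forms and on cohomology through the universal isogeny. Let $T_q$ be the usual operator, normalized so that it gives the trace of arithmetic Frobenius; this normalization does not depend on $k$. We use two known facts.

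\smallskip
(A) (\cite{We1,We2,GeeT,FC}) The space $H_k\otimes\overline\QQ_p$ is a direct sum of $G$-modules on which the $T_q$ are scalars. Each of them is a direct summand of a $4$-dimensional representation $\rho_\pi$ with $\tr\rho_\pi(\mathrm{Frob}_q)=T_q$. This $\rho_\pi$ is de Rham with weights $0,u,w+u,w+2u$. It has the same semisimplification as $\rho_\pi^\vee\otimes\mu_k$ for a character $\mu_k$. Every system of eigenvalues of a cusp form of weight $(j,k)$ occurs in $H_k$.

The character $\mu_k$ does not depend on $\pi$, since a Dirichlet character modulo $N$ is determined by its parity.

\smallskip
(B) (Taylor, Mok; see \cite[\S3]{Weiss}) An eigenform $F$ of general type and weight $(j,2)$ on $Y$ has a semisimple $4$-dimensional representation $\rho$ of $G$. It is unramified outside $p$, satisfies $T_qF=\tr\rho(\mathrm{Frob}_q)F$, and has Sen weights $0,0,w,w$.

\smallskip
We assume that such an $F$ exists and aim at a contradiction. We take $F$ and $\rho$ to be defined over a finite extension $E$ of $\QQ_p(\zeta_N)$.

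\section{Constructing Cohomology Classes}

Let $Y_\infty$ be the $\cK$-torsor of bases $e_1,\dots,e_4$ of the Tate module over the adic space of $Y$. The Hodge--Tate map sends the $e_i$ to sections of the Hodge bundle. These span a lattice $\omega^+$, which is a Lagrangian quotient of $(\widehat\cO^+)^4$. Let $s$ be the image of $e_1\wedge e_2$ in $\det\omega^+$, where $e_1,e_2$ span a Lagrangian.

By \cite[\S1]{PS} the lattice $\omega^+$ extends to the toroidal boundary and is commensurable with the usual one. Hence the sup norm $\|f\|$ of a modular form with respect to $\omega^+$ is finite, and a cusp form is arbitrarily small near the boundary. Isogenies of degree prime to $p$ commute with the Hodge--Tate map. So the $T_q$ have norm at most $1$ and commute with multiplication by $s$. We scale $F$ so that $\|F\|\le1$.

We need one of Scholze's substitutes for the Hasse invariant.

\begin{lemma}
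There is a scalar-valued modular form $A$ on $Y_{\QQ_p}$, of some weight $d>0$, with $\|A-s^d\|\le|p|$.
\end{lemma}
\begin{proof}
By the proof of \cite[Thm.\ 4.3.1]{S3}, at some finite level $\det\omega^+$ descends to an ample line bundle on a formal model of the minimal compactification, and $s$ descends modulo $p$. So a power of $s$ is congruent modulo $p$ to a modular form of that level. We may take this form to be defined over a finite extension of $\QQ_p$. Let $A$ be its norm to $Y_{\QQ_p}$. This works because all conjugates of $s$ are congruent to $s$ modulo $p$.
\end{proof}

From now on $n$ is large, $u=dp^n$ and $k=2+u$. We write $H_n,\cL_n$ for $H_k,\cL_k$, and we give $H_n$ the norm defined by $\cL_n$. A sequence is \emph{bounded} if it is bounded independently of $n$. The cusp form $F_n=A^{p^n}F$ has weight $(j,k)$ and satisfies
\begin{equation}\label{cong}
F_n\equiv s^uF\pmod{p^{n+1}}.
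\end{equation}

By \eqref{kempf} the identity of $V_k$ defines a class in equivariant cohomology
\[
\varepsilon_k\in H^3_{\GSp_4}(X,\cW_k^\vee\otimes V_k).
\]
Let $\Delta_m$ be the image of $\cK$ modulo $p^m$. The quotient $\omega^+/p^m$ defines a morphism of ringed topoi $\phi$ from $(Y_{C,\text{\'et}},\cO^+/p^m)$ to the $\Delta_m$-equivariant Zariski topos of $X/p^m$.

Let $\jmath:Y\to Y^*$ be the minimal compactification. A cusp form $f$ of weight $(j,k)$ with $\|f\|\le1$ gives a section of $\jmath_!\phi^*\cW_k$. We obtain classes
\[
f\cup\phi^*\varepsilon_k\in H^3(Y^*_C,\jmath_!(V_k\otimes\cO^+/p^m)),
\]
compatible in $m$. By \cite[Thm.\ 3.13]{S2} and d\'evissage, this group is almost isomorphic to $H^3_c(Y_C,V_k/p^m)\otimes\cO_C$. Passing to the limit and inverting $p$ gives a class
\[
\iota(f)\in H_n\otimes C .
\]
The map $\iota$ is linear. It commutes with $G_{\QQ_p}$ and with the $T_q$, since $\phi$ does.

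\begin{proposition}\label{bounded}
The $G_E$-invariant classes $\xi_n=c_k^{-1}\iota(F_n)$ are bounded.
\end{proposition}
\begin{proof}
Modulo $p^{n+1}$ the section $s^u$ of $(\det\cE)^u$ is $\cK$-invariant. So \eqref{cong} gives
\[
F_n\cup\phi^*\varepsilon_k=F\cup\phi^*(s^u\varepsilon_k),\qquad
s^u\varepsilon_k\in H^3_{\Delta_{n+1}}(X/p^{n+1},\cW_2^\vee\otimes V_k).
\]
The last group vanishes by \eqref{acyclic}. As $H^3_c(V_k)/p^{n+1}$ injects into $H^3_c(V_k/p^{n+1})$, the classes $p^{-n}\iota(F_n)$ are bounded. Finally $c_k/p^n$ tends to $dw^2/6\ne0$.
\end{proof}

\section{Restriction to a Cusp}

We now recover Fourier coefficients from cohomology classes, in the manner of Kato's explicit reciprocity law.

Let $(r_{ab})$ be a positive definite integral symmetric $2\times2$ matrix. Let $\cU/E$ be the product of the three circles $|Q_{ab}|=|p|^{r_{ab}}$. Mumford's family with periods $Q_{ab}^N$ gives a map $\cU\to Y$. We can make it land in any given dense open subset of $Y$. Indeed, for suitable radii one term dominates the Fourier expansion of a given non-zero scalar-valued form.

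Replacing $F$ by a translate under $\GSp_4(\ZZ/N)$, we may assume that $F\ne0$ on $\cU$. Fix a monomial $Q^{\mathbf m}$ and a linear form $v^*$ on $W=\Sym^j\QQ_p^2$ such that
\[
a(f)=v^*(\text{coefficient of $Q^{\mathbf m}$ in }f)
\]
is non-zero for $f=F$.

Let $\cU_\infty\to\cU_C$ be obtained by adjoining all $p$-power roots of the $Q_{ab}$. Its Galois group is $\Sigma=\ZZ_p(1)^3$. On $\cU_\infty$ the Tate module has a basis in which $e_1,e_2$ come from roots of the periods and $e_3,e_4$ from roots of unity. The Hodge--Tate map kills $e_3,e_4$ and sends $e_1,e_2$ to the canonical differentials.

Thus $\cU_\infty$ maps to a single point $x_0\in X(\ZZ_p)$, and $s=1$ on it. The group $\Sigma$ acts through an open subgroup of the unipotent radical of the stabilizer $\mathbf P$ of $x_0$. We write $\mathfrak n$ for the Lie algebra of this radical. The group $G_E$ acts by $\mathrm{diag}(1,1,\chi,\chi)$.

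On the big cell with origin $x_0$, the sections of $\cW_{k-3}$ form the space $W[Z]$ of $W$-valued polynomials in three variables. The action of $\mathfrak n$ raises the degree by one and depends polynomially on $k$. In degree $i$ the group $G_E$ acts by $\chi^i$.

\begin{lemma}\label{verma}
For large $n$ the map $\Sym(\mathfrak n)\otimes W\to W[Z]$ is bijective in degrees $\le w$, and its inverse in these degrees is bounded.
\end{lemma}
\begin{proof}
Since $k\to2$ in $\ZZ_p$, it suffices to prove bijectivity for $k=2$. The source is then the generalized Verma module of highest weight $(j-1,-1)$. Shifted by the half sum of the positive roots, this weight is $(w,0)$. The positive roots outside the Levi factor that pair positively with it are $(2,0)$ and $(1,1)$. They reflect it to $(-w,0)$ and $(0,-w)$.

The Weyl group of the Levi factor exchanges these two weights. So their contributions cancel in Jantzen's criterion \cite[\S9.13]{Hum}, and the module is simple. Hence the map is injective. In each degree both sides have the same dimension.
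\end{proof}

\begin{proposition}\label{ell}
There are $G_E$-equivariant linear maps $\ell_n:H^3(\cU_C,V_k)\to B$ with bounded images such that, after extension of scalars,
\[
\ell_n(\iota(f))=c_k\,a(f)\quad\text{in } B/t=C
\]
for all cusp forms $f$ of weight $(j,k)$.
\end{proposition}
\begin{proof}
Put $\mathbb B=\mathbb B^+_{\rm dR}(\cU_\infty)/t^{w+1}$. By almost purity \cite[\S\S5--6]{S1} we have a bounded equivariant map
\begin{equation}\label{coinv}
H^3(\cU_C,V_k)\to H^3(\Sigma,V_k\otimes\mathbb B)=\bigl(H^0(X,\cW_{k-3})\otimes\mathbb B\bigr)_\Sigma .
\end{equation}
An element $b\in\mathbb B$ is a series over $B$ in fractional powers of the $[Q_{ab}^\flat]$. Let $b_{\mathbf m}$ be its coefficient of $[Q^\flat]^{\mathbf m}$. For $\gamma\in\Sigma$ we have $(\gamma b)_{\mathbf m}=\exp(\langle\mathbf m,\log\gamma\rangle t)b_{\mathbf m}$, where $\langle\mathbf m,\cdot\rangle$ is a linear form on $\mathfrak n$.

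Define $\mu:W[Z]\to B$ to be zero in degrees $>w$, and in degrees $i\le w$ by
\[
\mu(n_1\cdots n_iv)=(-t)^i\langle\mathbf m,n_1\rangle\cdots\langle\mathbf m,n_i\rangle\,v^*(v)
\qquad(n_1,\dots,n_i\in\mathfrak n,\ v\in W).
\]
By Lemma \ref{verma} this is well defined and bounded on integral polynomials. The map $z\otimes b\mapsto\mu(z)b_{\mathbf m}$ is $\Sigma$-invariant and $G_E$-equivariant. Let $\ell_n$ be its composite with \eqref{coinv}.

Modulo $t$, the map $\mu$ is evaluation at $x_0$ followed by $v^*$. Evaluation of sections sends $\varepsilon_k$ into
\[
H^3_{\GSp_4}(X_{\QQ_p},\End(\Sym^j\cE)\otimes\Omega^3)=H^3(\mathbf P,\End W\otimes\Lambda^3\mathfrak n).
\]
This is the space of invariants of the Levi factor in $\Lambda^3\mathfrak n^\vee\otimes\End W\otimes\Lambda^3\mathfrak n$. It is therefore a line, spanned by $\mathrm{id}\otimes\varepsilon$, where $\varepsilon$ is the equivariant class in $H^3(X,\Omega^3)$ of trace $1$. This description also shows that $\varepsilon$ has non-zero restriction to $\Sigma$.

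The image of $\varepsilon_k$ has trace $\operatorname{rank}V_k$, while $\mathrm{id}\otimes\varepsilon$ has trace $j+1$. So that image is $c_k\,\mathrm{id}\otimes\varepsilon$. Hence $\ell_n(\iota(f))=\kappa c_ka(f)$ with $\kappa\in\QQ_p^\times$ independent of $n$ and $f$. Divide $\ell_n$ by $\kappa$.
\end{proof}

For $\lambda\in\QQ_p[G]$ let $\mathbf t_n(\lambda)$ be the Hecke operator on $H_n$ with eigenvalues $\tr\rho_\pi(\lambda)$. If $T$ is a polynomial over $\ZZ_p$ in the $T_q$, then $TF_n\equiv s^uTF$ modulo $p^{n+1}$. So $\ell_n(T\xi_n)=a(TF_n)$ tends to $a(TF)$, uniformly in $T$. By Chebotarev's theorem, for every polynomial $\Phi$ over $\QQ_p$ we get
\begin{equation}\label{limit}
\ell_n\bigl(\Phi(\mathbf t_n(\lambda_1),\mathbf t_n(\lambda_2),\dots)\,\xi_n\bigr)\longrightarrow
a(F)\,\Phi(\tr\rho(\lambda_1),\tr\rho(\lambda_2),\dots).
\end{equation}

\section{The de Rham Property}

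\begin{proposition}\label{dR}
The representation $\rho$ is de Rham at $p$.
\end{proposition}
\begin{proof}
Put $\tau_n(\lambda)=\ell_n(\mathbf t_n(\lambda)\xi_n)\in E$. Write $F_n$ as a sum of eigenforms $f$ over $\overline\QQ_p$, with semisimple Galois representations $\rho_f$. Then
\[
\tau_n=\sum_fa(f)\tr\rho_f .
\]

\emph{Step 1: a common Banach algebra.} (Compare \cite{P3}.) Let $Y_m$ be the moduli scheme of level $p^m$. Both $G$ and the $T_q$ act on $H^3_c(Y_{\overline\QQ},V_k/p^m)$ through the endomorphisms of $R\Gamma_c(Y_{m,\overline\QQ},\ZZ/p^m)$ in the derived category of $\Delta_m$-modules. This ring is finite and independent of $k$. So their image in $\prod_n\End(\cL_n/p^m)$ is finite, and it injects into finitely many of the factors. It follows that there is an open normal subgroup $G_0\subset G$ on which $\mathbf t_n\equiv4$ modulo $p^m\End(\cL_n)$ for all $n$.

Let $\Lambda_0\subset\QQ_p[G]$ be the ring generated by $\ZZ_p[G]$ and the $(\sigma-1)/p^2$ with $\sigma\in G_0$. By \cite[\S4]{Pr} there is an integer $r$ with the following property. A product of $r$ matrices of size $4$ is a universal linear combination of shorter words in them, and the coefficients are rational polynomials without constant term in traces of non-empty words.

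For $m$ large and the elements $(\sigma-1)/p^2$, these coefficients are Hecke operators that preserve $\cL_n$. Fix such an $m$. Then each $\rho_\pi(\Lambda_0)$ is bounded, and both $\Lambda_0$ and $\mathbf t_n(\Lambda_0)$ map $\cL_n$ into $p^{-2r}\cL_n$. So the $\tau_n$ are bounded on $\Lambda_0$, and by \eqref{limit} so is $\tr\rho$. As $\rho$ is semisimple, $\rho(\Lambda_0)$ is bounded.

For each $n$ map $\QQ_p[G]$ to a product of matrix algebras, by $\rho$ and the $\rho_\pi$ belonging to $H_n$. The image of $\Lambda_0$ is an order in the image, and it defines a seminorm on $\QQ_p[G]$. Let $\cA$ be the completion for the supremum of these seminorms. The representations $\rho$ and $\rho_\pi$ extend to $\cA$. So do the $\tau_n$ and the actions on the $H_n$, with bounded norms. Hence $\tau_n\to a(F)\tr\rho$ pointwise on $\cA$, and also on $\cA\hot B$.

The map $\sigma\mapsto[\sigma]$ from $G_{\QQ_p}$ to $\cA^\times$ is continuous. Indeed, the subgroups of $G_0\cap G_{\QQ_p}$ given by $\|[\sigma]-1\|\le p^{-i}$ are closed. Their successive quotients are elementary abelian, hence finite by local class field theory.

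\emph{Step 2: the connection.} We apply Sen's theory with coefficients in $\cA$; see \cite{Sen}, or the proof of \cite[Prop.\ 3.2.6]{BC}, which works for any Banach algebra. It gives a finite extension $L/E$ and $M\in(\cA\hot C)^\times$ such that the cocycle $U_\sigma=M^{-1}[\sigma]\sigma(M)$ on $G_L$ is trivial on $\ker\chi$ and has values in $\cA\otimes L$. We take $L$ high in its cyclotomic tower $L_\infty$, and let $\gamma$ generate $\mathrm{Gal}(L_\infty/L)$.

As in \cite[\S3]{Fo} we lift $M$ to $\cA\hot B$, one power of $t$ at a time, so that $U$ stays trivial on $\ker\chi$ and has values in $\cA\otimes L[t]$. At step $i$ the error on $\ker\chi$ is a coboundary by \cite{T1}. The remaining error at $\gamma$ lies in $\cA\hot\widehat L_\infty$. Its component in the kernel of Tate's normalized trace can be removed. Indeed, on that kernel $z\mapsto\chi(\gamma)^iU_\gamma\gamma(z)-zU_\gamma$ is a small perturbation of the invertible operator $\gamma-1$.

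On $D=M\cdot(\cA\otimes L[t]/t^{w+1})$ we now have the bounded operator $\nabla=\log\gamma/\log\chi(\gamma)$. For a finite-dimensional representation $V$ of $\cA$, the specialization $D(V)\subset V\otimes B$ is Fontaine's differential module modulo $t^{w+1}$. We recall two facts from \cite[\S3]{Fo}. If $V$ is de Rham, then $D(V)$ has a basis of eigenvectors of $\nabla$ whose eigenvalues are the weights of $V$. Conversely, $\rho$ is de Rham if $\nabla$ is semisimple on $D(\rho)$, because its Sen weights are $0$ and $w$.

\emph{Step 3: bounded matrix coefficients.} The invariant class $\xi_n$ lies in $D(H_n)/t$. As $M$ and $M^{-1}$ act with bounded norms, it has a bounded lift to $D(H_n)$. Apply to this lift the bounded operator
\[
\prod_{h\in\{0,u,w+u,w+2u\}}\ \prod_{i=1}^w\Bigl(1-\frac\nabla{h+i}\Bigr),
\]
which kills $tD(H_n)$. The result is the unique $G_L$-invariant lift $\tilde\xi_n\in H_n\otimes B$ of $\xi_n$. So the $\tilde\xi_n$ are bounded.

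Let $\Pi_-$ and $\Pi_+$ be the equivariant projectors of $\rho_\pi\otimes B$ onto the summands of weight $0$ and $w+2u$. They are well defined and have rank one, since $u>w$. By equivariance $\ell_n=\ell_n\Pi_-$, and $\Pi_-$ fixes the invariant lift of each $c_k^{-1}\iota(f)$. The value of $\ell_n$ on that lift is fixed by an open subgroup of $G_L$. So it lies in $\overline\QQ_p$ and equals $a(f)$. Since $\Pi_-\sigma\Pi_-=\tr(\sigma\Pi_-)\Pi_-$, we find for $\sigma\in G$
\[
\Psi_n(\sigma):=\sum_fa(f)\tr(\rho_f(\sigma)\Pi_-)=\ell_n((\sigma\otimes1)\tilde\xi_n).
\]
Thus $\Psi_n(\sigma)$ is bounded in $B$. By the self-duality in (A), the same sum with $\Pi_+$ in place of $\Pi_-$ equals $\mu_k(\sigma)\Psi_n(\sigma^{-1})$.

\emph{Step 4: the limit.} Let $P_n$ be the polynomial of degree $<4(2w+1)$ with
\[
P_n(i+bu)=(b-1)u\qquad(0\le i\le2w,\ 0\le b\le3).
\]
As $u\to0$ in $\ZZ_p$, the $P_n$ converge to a polynomial $P$ with $P(x)\equiv x-i$ modulo $(x-i)^4$ for $0\le i\le2w$. So the elements $\nu_n=(P_n(\nabla)M)M^{-1}$ converge in $\cA\hot B$ to $\nu=(P(\nabla)M)M^{-1}$.

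By construction $\rho_f(\nu_n)=u(\Pi_+-\Pi_-)$, while $\rho(\nu)$ is the $B$-linear extension of the nilpotent part of $\nabla$ on $D(\rho)$. For $\sigma\in G$ we conclude that
\[
a(F)\tr\rho(\sigma\nu)=\lim\tau_n(\sigma\nu_n)=\lim u\bigl(\mu_k(\sigma)\Psi_n(\sigma^{-1})-\Psi_n(\sigma)\bigr)=0 .
\]
The matrix $\rho(\nu)$ lies in the $B$-span of $\rho(G)$, on which the trace form is non-degenerate. So $\rho(\nu)=0$.

We have computed with one embedding of $E$ in $B$. This suffices, because $G_{\QQ_p}$ permutes the embeddings transitively.
\end{proof}

\section{Congruences from Hyperplane Arrangements}

Let $\Lambda\subset\QQ_p[G]$ be the ring generated by $\ZZ_p[G]$ and the elements $(\sigma-1)/N$ with $\sigma\in G_K$. For $N=4$ we also adjoin all $(\sigma-1)/2$ with $\sigma\in G$.

\begin{lemma}\label{arr}
There is a smooth threefold $\cM/\QQ$ with a dominant map to $Y$ such that $H^3(\cM_{\overline\QQ},V_k)\otimes\QQ_p$ has a $\Lambda$-stable lattice. This lattice agrees with the image of the integral cohomology up to a power of $p$ independent of $k$.
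\end{lemma}
\begin{proof}
By Brieskorn's theorem, the cohomology with finite constant coefficients of a complement of affine hyperplanes is generated by the Kummer classes of their equations.

\emph{The case $N=3$.} The complex reflection group $C_3\times\mathrm{Sp}_4(\FF_3)$ acts on $K^4$, with basic invariants $I_{12},I_{18},I_{24},I_{30}$. For a suitable choice of these, the curves
\[
y^2=x^5+I_{12}x^3+I_{18}x^2+I_{24}x+I_{30}
\]
are smooth away from the $40$ reflecting hyperplanes, and the $3$-torsion of their Jacobians is constant over $K$ \cite[\S3]{CCR}. Let $\cM$ be the complement of these hyperplanes in an affine hyperplane that does not pass through $0$. We regard it as a scheme over $\QQ$.

The sheaf $V_k/3$ is constant and the hyperplanes are defined over $K$. So $G_K$ acts trivially on $H^3(\cM_{\overline\QQ},V_k/3)$, which contains $H^3(\cM_{\overline\QQ},V_k)/3$. This proves the lemma for $N=3$.

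\emph{The case $N=4$.} Let $\cM_0\subset\mathbb A^3$ parametrize the smooth curves $y^2=\prod_{i=1}^5(x-\alpha_i)$ with $\alpha_1=0$ and $\alpha_2=1$. Their Jacobians have a level $2$ structure. Let $\cM\to\cM_0$ be the torsor of its lifts to level $4$. Its group $\Delta$ is elementary abelian.

We use the sum of the lattices given by $H^3(\cM_{0,\overline\QQ},\cF)$, where $\cF$ runs over the twists of $V_k$ by the characters of $\Delta$. Since $\cM_0$ is affine of dimension $3$, the functor $H^3$ commutes with reduction modulo $2$ and $4$. The sheaf $\cF/2$ is constant, so $G$ acts trivially modulo $2$. It remains to show that $G_K$ acts trivially modulo $4$.

Let $\kappa_{ab}\in H^1(\cM_{0,K},\FF_2)$ be the Kummer class of $\alpha_a-\alpha_b$. It lifts to $\ZZ/4$ because $\sqrt{-1}\in K$. We have $\kappa_{12}=0$ and $\kappa_{ab}^2=0$. The Steinberg relation gives
\[
\kappa_{am}\kappa_{bm}=\kappa_{ab}(\kappa_{am}+\kappa_{bm})\qquad(a<b<m).
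\]
So every monomial in the $\kappa_{ab}$ is a sum of monomials whose factors have distinct larger indices in $\{3,4,5\}$. All products of four classes therefore vanish, already over $K$.

The $4$-torsion of the Jacobians is defined over the extension of $K(\cM_0)$ by the $\sqrt{\alpha_a-\alpha_b}$ \cite{Ye}. Hence the boundary map on $\cM_{0,K}$ of
\[
0\to\cF/2\to\cF/4\to\cF/2\to0
\]
is the Bockstein map plus the cup product with a matrix of linear combinations of the $\kappa_{ab}$. It kills the product of a constant section of $\cF/2$ with any three classes $\kappa_{ab}$. These products thus lift to $H^3(\cM_{0,K},\cF/4)$. The lifts are $G_K$-invariant, and by Nakayama's lemma they generate $H^3(\cM_{0,\overline\QQ},\cF/4)$.
\end{proof}

\begin{proposition}\label{small}
If $\rho$ is absolutely irreducible, then $\rho(\Lambda)$ is bounded.
\end{proposition}
\begin{proof}
Choose $\cU$ over a dense open subset of $Y$ above which $\cM$ is finite \'etale. Using the trace of this covering, $\ell_n$ factors through a bounded linear form on $H^3(\cM_{\overline\QQ},V_k)$. By Lemma \ref{arr} the sets $\ell_n(\Lambda\cL_n)$ are bounded.

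Choose $\sigma_1,\dots,\sigma_{16}\in G$ whose images under $\rho$ form a basis of the matrix algebra. Let $\delta$ and $(\delta_{ab})$ be the determinant and the adjugate of the matrix $(\mathbf t_n(\sigma_a\sigma_b))$. On $H_n$ we have
\[
\delta\,\mathbf t_n(\lambda)=\sum_{a,b}\sigma_a\lambda\sigma_b\,\delta_{ab}.
\]
Indeed, this identity of $4\times4$ matrices holds when the $\sigma_a$ form a basis, and hence always.

The $\delta_{ab}$ preserve $\cL_n$. So $\ell_n(\delta\,\mathbf t_n(\lambda)\xi_n)$ is bounded independently of $n$ and of $\lambda\in\Lambda$. By \eqref{limit} its limit is a fixed non-zero multiple of $\tr\rho(\lambda)$. Thus $\tr\rho(\Lambda)$ is bounded. Since $\Lambda$ is a ring containing the $\sigma_a$, so is $\rho(\Lambda)$.
\end{proof}

\section{The Sen Operator and Complex Conjugation}

Put $K_i=\QQ_p(\zeta_{p^iN})$, and let $\widehat K_\infty$ be the completed union of these fields. Let $\cG$ be the Galois group of the maximal pro-$p$ extension of $K$ unramified outside $p$.

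The field $K$ has class number one and a single prime over $p$. Class field theory therefore gives an isomorphism
\[
\psi:\cG^{\rm ab}\xrightarrow{\sim}1+\mathfrak f\,\cO_{K_0},\qquad \mathfrak f=(1+\sqrt{-1})^3\ \text{ or }\ 3,
\]
and the inertia group at $p$ maps onto $\cG^{\rm ab}$, hence onto $\cG$. The character $\psi$ is that of an elliptic curve with complex multiplication by $K$. It satisfies $\psi\bar\psi=\chi$, and $\log\bar\psi$ is trivial in $H^1(K_0,C)$ \cite{T1}.

Define $\lambda_1,\lambda_2:\cG\to\ZZ_p$ and $\eta\in K_0$ by
\begin{align*}
p=2:&\quad\log\psi=(2+2\sqrt{-1})\lambda_1+4\sqrt{-1}\,\lambda_2,&\eta&=-(1+\sqrt{-1})/2,\\
p=3:&\quad\log\psi=\tfrac32\lambda_1+3\sqrt{-3}\,\lambda_2,&\eta&=1/(2\sqrt{-3}).
\end{align*}
Then $\log\chi=N\lambda_1$, and $\lambda_2=\eta\lambda_1$ in $H^1(K_0,C)$. With $v(p)=1$ we have $v(\eta)=-1/2$. Moreover $v(\eta-\bar\eta)$ is $0$ for $p=2$ and $-1/2$ for $p=3$.

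Choose $g,h\in G_{K_0}$ dual to $\lambda_1,\lambda_2$. They generate $\cG$. For $p=2$ we can and do take $h=gcg^{-1}c$ in $\cG$.

\begin{proposition}\label{gen}
Let $\rho'$ be a representation of $G$ over $E$ that is unramified outside $p$ and Hodge--Tate at $p$, with Sen operator $\Theta$. Suppose that $\rho'(\Lambda)$ is bounded. Then the $C$-algebra generated by $\Theta$ and $\rho'(c)$ contains $\rho'(G)$.
\end{proposition}
\begin{proof}
The group $\rho'(G_K)$ is pro-$p$, so it is a quotient of $\cG$. Put $x=\rho'(g)-1$ and $y=\rho'(h)-1$, and let $\cR$ be the $\QQ_p$-algebra that they generate.

Call a pair $0<\alpha\le\beta$ \emph{admissible} if every monomial with $m$ factors $x$ and $m'$ factors $y$ has valuation at least $m\alpha+m'\beta$, up to a constant. Such a pair defines a submultiplicative valuation $v$ on $\cR\otimes C$. It is the quotient of the Gauss valuation on the free algebra with $v(x)=\alpha$ and $v(y)=\beta$.

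We write $O(r)$ for an element with $v\ge r$. We write $r^-$ for a number below $r$ that can be taken arbitrarily close to $r$. Put $\theta=1/(p-1)$. We follow Sen's construction and keep track of the constants.

\emph{Step 1: descent to $\widehat K_\infty$.} Let $H=\ker\chi\subset G_{K_0}$. Its image in $\cG$ is the closed normal subgroup generated by $h$. Hence
\[
\rho'(\tau)=1+\lambda_2(\tau)y+O(\alpha+\beta)\qquad(\tau\in H).
\]
The group $H^1(H,\cO_C)$ is killed by the maximal ideal of $\cO_C$ \cite{T1}. So $\lambda_2(\tau)=b-\tau b$ on $H$ for some $b\in C$ with $v(b)\ge0^-$.

Twisting by $1+by$ makes the cocycle $1+O((\alpha+\beta)^-)$ on $H$, and successive approximation then makes it trivial there. We obtain $M_0=1+O(\beta^-)$ such that $U_\sigma=M_0^{-1}\rho'(\sigma)\sigma(M_0)$ is trivial on $H$ and
\begin{equation}\label{U}
U_g=1+x+zy+O((\alpha+\beta)^-),\qquad z=gb-b\in\widehat K_\infty .
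\end{equation}
Let $R_i:\widehat K_\infty\to K_i$ be the normalized trace. The class of $\lambda_2$ is $R_0(z)\lambda_1$, so $R_0(z)=\eta$.

\emph{Step 2: descent to $K_i$.} The field $\widehat K_\infty$ has a topological $K_i$-basis of $p$-power roots of unity. On $\cR\otimes\widehat K_\infty$ let $v_i$ be the least valuation of a coordinate. It is submultiplicative and Galois invariant, and
\[
v-\frac1{2p^i}\le v_i\le v .
\]
The map $R_i$ does not lower $v_i$.

On $\ker R_i$ the operator $g^{p^i}-1$ has an inverse that lowers $v_i$ by at most $\theta$. Indeed, it divides $\gamma-1$ for every power $\gamma$ of $g^{p^i}$. For a suitable such $\gamma$, the operator $\gamma-1$ multiplies each root of unity of a given order, not in $K_i$, by a conjugate of $\zeta_p-1$.

Suppose that $v_i(U_g-1)\ge r>\theta$. Twist repeatedly by $1+(1-g^{p^i})^{-1}(1-R_i)U_{g^{p^i}}$. Each twist raises the valuation of the component in $\ker R_i$ by at least $r-\theta$. As in \cite[\S3.2]{BC} we get $M_1$ with $v_i(M_1-1)\ge r-\theta$ such that $U'_\sigma=M_1^{-1}U_\sigma\sigma(M_1)$ has values in $\cR\otimes K_i$. We may assume that $R_iM_1=1$. Applying $R_i$ to $M_1U_g'=U_g\,g(M_1)$ gives
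\begin{equation}\label{Uprime}
U_g'=R_iU_g+O(2r-\theta).
\end{equation}
With $M=M_0M_1$, the Sen operator is given by
\[
p^iN\,\Theta=M\log(U'_{g^{p^i}})M^{-1}.
\]

\emph{Step 3: a better pair.} We claim that $(2,5/2)$ is admissible for $p=2$, and that $(1/2+\delta,1+\delta)$ is admissible for $p=3$ and some $\delta>0$.

For $p=2$ we have $\rho'(g)\equiv1$ modulo $4$ and $\rho'(c)\equiv1$ modulo $2$ in $\rho'(\Lambda)$. So their commutator $\rho'(h)$ is $1$ modulo $8$, which proves the claim.

For $p=3$ the pair $(1,1)$ is admissible. Apply Step 2 to it with $i=1$ and $r=(5/6)^-$. Then $U'_g=R_1U_g+O((7/6)^-)$. The trace $3R_0$ from $K_1$ to $K_0$ raises $v$ by at least $1/2$. With \eqref{U} this gives
\[
U'_{g^3}=1+3R_0(U'_g-1)+O((5/3)^-)=1+3\eta y+O((5/3)^-).
\]
Since $M=1+O((1/3)^-)$, we get $9\Theta=3\eta y+O(5/3)$, that is,
\[
y/3=\Theta/\eta+O(1/6).
\]
The eigenvalues of $\Theta$ are integers, so the powers of $\Theta/\eta$ tend to $0$. Hence $v((y/3)^{m_0})\ge1/6$ for some $m_0$.

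A monomial with $m$ factors $x$ has at most $m+1$ blocks of factors $y$. Its valuation is therefore at least $m+m'+\frac16(m'/m_0-m-1)$. This proves the claim with $\delta=1/(6m_0)$.

\emph{Step 4: solving for $x$ and $y$.} Use the pair of Step 3, for which $\beta=\alpha+1/2$ and $\alpha>\theta$. Step 2 applies with $i=0$ and $r=\alpha^-$. The higher terms of the logarithm and the conjugation by $M$ both contribute $O(2r-\theta)$. So \eqref{U} and \eqref{Uprime} give
\[
N\Theta=x+\eta y+O(2\alpha-\theta).
\]
Choose $\sigma\in G_{\QQ_p}$ outside $G_{K_0}$ with $\rho'(\sigma)=\rho'(c)$. The operator $\Theta$ commutes with the semilinear action of $\sigma$. Hence
\[
N\rho'(c)\Theta\rho'(c)=N(1\otimes\sigma)\Theta=x+\bar\eta y+O(2\alpha-\theta).
\]

Let $\cR'\subset\cR\otimes C$ be the algebra generated by these two elements. Solving the two linear equations gives $x',y'\in\cR'$ with
\[
x'=x+O(\alpha+\delta'),\qquad y'=y+O(\beta+\delta'),
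\]
where $\delta'=1/2$ for $p=2$ and $\delta'=\delta$ for $p=3$. Now replace $x,y$ by $x',y'$ in every monomial. This shows that each $z\in\cR\otimes C$ differs from an element of $\cR'$ by $O(v(z)+\delta'/2)$. So $\cR'$ is dense in the finite-dimensional space $\cR\otimes C$, and equals it.
\end{proof}

\section{Cusp Forms of Level at Most Four}\label{sec-proof}

We need a case of the Fontaine--Mazur conjecture that follows quickly from known results. For $p=2$ it is also contained in \cite{OAI}, and the count of parameters below is that of \cite[Thm.\ H]{Che}.

\begin{lemma}\label{FM}
Let $r:G\to\GL_2(\overline\QQ_p)$ be irreducible, unramified outside $p$, and de Rham with weights $0,w$. Then $r$ comes from a newform of weight $w+1$.
\end{lemma}
\begin{proof}
For $p=2,3$ every $2$-dimensional representation over $\overline\FF_p$ unramified outside $p$ is reducible \cite{T2,Se}. So $r$ factors through $\cG\rtimes\langle c\rangle$. This group is generated by $c$ and one element $\gamma$, namely $g$ for $p=2$ and $gh$ for $p=3$. Hence $r(c)$ is not scalar. So $r$ is odd, with residual representation $1\oplus\bar\chi$. Its restriction to $G_{\QQ_p}$ has the same image as $r$, so it is irreducible too.

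The traces of an odd $2$-dimensional representation of this group are universal power series in $\tr\gamma$, $\tr c\gamma$ and $\det\gamma$, centred at their residual values. So the $p$-adic Hecke algebra $\mathbb T$ of tame level $1$ is a quotient of $\ZZ_p[[T_1,T_2,T_3]]$. It has dimension at least $4$ \cite[Cor.\ 2.28]{Em}, so it equals this ring. Thus $r$ is a point of $\mathbb T$.

An irreducible point of $\mathbb T$ occurs in the completed cohomology of modular curves, by \cite[Cor.\ 6.3.6]{P1} and \cite[\S7]{PT}. An irreducible representation that occurs there and is de Rham with weights $0,w$ comes from a cusp form of weight $w+1$ \cite[Thm.\ 1.1.2]{P2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nogeneral}]
By Proposition \ref{dR} the Sen operator of $\rho$ satisfies $\Theta^2=w\Theta$.

Suppose that $\rho$ is absolutely irreducible. By Propositions \ref{small} and \ref{gen}, the two involutions $1-2\Theta/w$ and $\rho(c)$ generate the algebra of $4\times4$ matrices. This is impossible, since an irreducible representation of a dihedral group has dimension at most $2$.

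So $\rho$ is reducible, and we argue as in \cite{Weiss}. The transfer of $\pi$ to $\GL_4$ is cuspidal. By \cite{JS} the eigenvalues of $\rho(\mathrm{Frob}_q)$ therefore have absolute values strictly between $q^{(w-1)/2}$ and $q^{(w+1)/2}$. The determinant of a constituent of dimension $m$ is $\chi^e$ times a character of finite order, where $e\in w\ZZ$ is the sum of its weights. Thus $|e-mw/2|<m/2$.

This excludes $m=1$, and for $m=2$ it forces $e=w$. So $\rho$ is a sum of two representations as in Lemma \ref{FM}. The transfer of $\pi$ then agrees almost everywhere with an isobaric sum, which contradicts its cuspidality \cite{JS}.
\end{proof}

Recall the multiplicity formula for Yoshida type \cite[Thm.\ 5.2]{We2}. A member of the packet of $\{f,g\}$ is automorphic, with multiplicity one, if and only if it is non-generic at an even number of places. In our case it is non-generic at infinity.

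\begin{proof}[Proof of Corollary \ref{para}]
The first two assertions follow from Theorem \ref{main} and the description of the lifts in \cite[Thm.\ 1.1]{CG}.

For $e\mid N$, conjugation by $\mathrm{diag}(1,1/e,1,e)$ takes $\Gamma_2[N]$ into the paramodular group of level $eN$. So the paramodular forms in question are sums of Yoshida lifts. A Yoshida lift has a non-generic tempered component at some prime, and such a component has no paramodular vector \cite[Thm.\ 7.5.2]{RS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
The dimension is $\frac12\sum\dim\pi_3^{\cK}$. The sum is over unordered pairs of distinct newforms that are unramified outside $3$ and discrete series at $3$, and $\pi_3$ is the non-generic member of the local packet. These local dimensions were found by R\"osner \cite{Ro}; we give a short computation.

Let $\mathbf D$ be the quaternion division algebra over $\QQ_3$, with maximal order $\mathfrak O$ and maximal ideal $\mathfrak P$. Let $\sigma_1,\sigma_2$ be the representations of $\mathbf D^\times$ attached to the pair. By \cite{GanT} the representation $\pi_3$ is the theta lift
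\[
\mathrm{Hom}_{\mathrm{SO}(\mathbf D)}(\sigma_1\otimes\sigma_2^\vee,\mathcal S(\mathbf D^2)).
\]
A Schwartz function is fixed by $\cK\cap\mathrm{Sp}_4$ exactly when it and its Fourier transform are supported on $(\mathfrak P^{-1})^2$. So the invariants are the functions on $(\mathfrak P^{-1}/\mathfrak O)^2=\FF_9^2$.

The group $\mathrm{SO}(\mathbf D)$ acts on $\FF_9^2$ through the dihedral group of order $8$. Non-trivial rotations have one fixed point and reflections have nine. So the trivial character occurs $15$ times and the determinant $6$ times. Each of the other two characters occurs $10$ times, and the $2$-dimensional representation occurs $20$ times.

A pair of units $(a,b)$ acts on $\FF_9$ by $a/\bar b$, and a pair of equal uniformizers acts by a reflection. Hence only tame $\sigma_i$ contribute, and $\dim\pi_3^{\cK}$ is
\begin{itemize}
\item $15$ if $\sigma_1=\sigma_2$ is a character;
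\item $6$ if $\sigma_1,\sigma_2$ are characters whose quotient is unramified quadratic;
\item $20$ if $\sigma_1=\sigma_2$ has dimension $2$;
\item $0$ otherwise.
\end{itemize}

The characters correspond to the newforms on $\Gamma_0(3)$ and their quadratic twists. They give the first three terms of the formula.

The cuspidal representations of $\mathrm{SL}_2(\FF_3)$ have dimensions $1,1,2$. Their multiplicities in the ring of elliptic modular forms of level $3$ have generating series $t^4$, $t^8$ and $t^5+t^7$, divided by $(1-t^4)(1-t^6)$. For even $k$ there is one possible $\sigma_i$ of dimension $2$, and it belongs to $b_k$ newforms. For odd $k$ there are two, and each belongs to $b_k$ newforms. This gives the remaining terms.
\end{proof}

\section{Other Levels}

We now construct forms that are not Yoshida lifts. The constructions themselves are known.

\begin{lemma}\label{AI}
Let $p$ be an odd prime and let $L$ be the quadratic field ramified only at $p$. Let $\sigma$ be a cuspidal representation of $\mathrm{PGL}_2$ over $L$ of parallel weight $j+2$. Suppose that $\sigma$ is unramified outside $p$, is a tame principal series at $p$, and is not a base change. Then there is a $\pi$ of general type of weight $(j,2)$ and level $p$.
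\end{lemma}
\begin{proof}
The automorphic induction of $\sigma$ to $\GL_4$ is cuspidal and symplectic, and its archimedean parameter is that of weight $(j,2)$. By \cite{Arthur} it is the transfer of a discrete $\pi$ that is holomorphic at infinity and unramified outside $p$. This $\pi$ is cuspidal because $\pi_\infty$ is tempered.

The parameter of $\pi_p$ is $\tau\oplus\tau^\vee$ with $\tau$ tame. So $\pi_p$ is a constituent of the parabolic induction of a depth zero representation of $\GL_2\times\GL_1$. Every such constituent has vectors fixed by the principal congruence subgroup of level $p$, by Jacquet's lemma.
\end{proof}

For $p=3$ and $7$ the lemma applies to each eigenclass in $H^1_{\rm cusp}(\mathrm{SL}(2,\cO_L),\Sym^j\otimes\overline{\Sym}{}^j)$ that is not a base change. Indeed, we may take the class to transform under $\mathrm{PGL}(2,\cO_L)$ by a character of the determinant. Since $-1$ is not a square modulo $p$, this character is either trivial or the Legendre symbol. As $L$ has class number one, we get a $\sigma$ that is unramified outside $p$ and is unramified at $p$ up to a tame quadratic twist. For $p=3$ this contradicts the positive half of Theorem \ref{main}, which proves Corollary \ref{bianchi}.

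\begin{proof}[End of the proof of Theorem \ref{main}]
Every $N\ge5$ is divisible by $6$, $8$, $9$ or a prime $p\ge5$. So it suffices to treat these levels. Note that Yoshida lifts are tempered at the unramified primes, by Deligne's theorem.

\emph{Level $5$.} For $\QQ(\sqrt5)$, the Hilbert cusp forms of level one and large even weight separate general points of the modular surface. So they are not all symmetric. Some eigenform is therefore not a base change, and Lemma \ref{AI} applies.

\emph{Level $7$.} For $\QQ(\sqrt{-7})$ and $j=12$, the base change classes have codimension two in the cuspidal cohomology \cite[\S1.2]{FGT}. So Lemma \ref{AI} applies again.

\emph{Prime levels $p\ge11$.} The curve $X_{\rm ns}^+(p)$ has positive genus, and its Jacobian is isogenous to the new part of the Jacobian of $X_0^+(p^2)$ \cite{Chen}. So there is a newform of weight $2$, level $p^2$ and root number $-1$. By \cite{SZ} there is then a non-zero Jacobi cusp form of weight $2$ and index $p^2$. Its Gritsenko lift \cite{Gr} is a non-tempered paramodular cusp form of weight $(0,2)$ and level $p^2$. A translate of it lies in $S_{0,2}(\Gamma_2[p])$.

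\emph{Levels $6$, $8$ and $9$.} Let $\zeta=\zeta_4$ for $N=8$ and $\zeta=\zeta_3$ otherwise. Let $\mathfrak a$ be $N$ times the inverse different of $\ZZ[\zeta]$. With the quadratic form $|x|^2/N$ this is an even lattice of level $N$, and its dual is $\ZZ[\zeta]$. So the theta series with pluriharmonic coefficient
\[
\sum_{(x_1,x_2)\equiv(1,\zeta)\bmod\mathfrak a}\operatorname{Im}(\bar x_1x_2)\,
\exp\Bigl(\frac{2\pi i}N\sum_{a,b}\operatorname{Re}(\bar x_ax_b)\tau_{ab}\Bigr)
\]
lies in $S_{0,2}(\Gamma_2[N])$. Distinct units are incongruent modulo $\mathfrak a$, so the term of $(1,\zeta)$ is not cancelled. The series is therefore non-zero. It is a theta lift from an orthogonal group in two variables, so it is not tempered \cite{Ra}.
\end{proof}

In levels $5$ and $7$ these examples are of general type. The others have $j=0$. We do not decide whether level $6$, for instance, has forms with $j>0$ that are not Yoshida lifts.

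\end{document}
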